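\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\setlist[enumerate,1]{label={\rm(\roman*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{const}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
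\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}

\title[Griffiths groups of supersingular abelian varieties]{Cartier operators, Fermat curves, and Griffiths groups of supersingular abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Griffiths group of codimension $2$ cycles on an arbitrary supersingular abelian variety $A$ over $\overline{\F}_p$. Gordon and Joshi proved that this group is $p$-primary torsion and left it undetermined. We identify it with an explicit quotient of the third exterior power of the Dieudonn\'e module of $A$. It is infinite whenever $\dim A\geq 3$, contrary to a vanishing statement in the literature. We deduce that every torsion class in $H^4(A,\Z_p(2))$ is algebraic. The cycles come from a family of Fermat curves, and they are detected by a trilinear form on $\alpha_p$-torsors.
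\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Griffiths group $\Griff^2(X)$ of a smooth projective variety $X$ is the group of homologically trivial cycles of codimension $2$ modulo algebraic equivalence. There are several ways of showing that it is nonzero, but a nonzero Griffiths group can rarely be computed; \textit{cf}.\ the introduction of \cite{Schreieder}. This paper carries out the computation for supersingular abelian varieties over $k=\overline{\F}_p$.

Let us recall what is known. Schoen \cite{Schoen} showed that the Griffiths group of the cube of the Fermat cubic curve is $p$-primary torsion when that curve is supersingular. Using work of Fakhruddin \cite{Fakhruddin}, Gordon and Joshi extended this as follows.

\begin{thm}[{\cite[Theorem 5.1]{GJ}}]\label{thm:GJ}
If $A$ is a supersingular abelian variety over $k$, then $\Griff^2(A)$ is a $p$-primary torsion group.
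\end{thm}

They left open the question of what this $p$-primary group is. An upper bound comes from Gros and Suwa \cite{GrosSuwa}, who embed the $p$-primary torsion $\CH^2(A)\{p\}$ in $H^3(A,\Q_p/\Z_p(2))$. Unlike its $\ell$-adic counterpart, this cohomology group has a unipotent part, governed by the dominoes of Illusie and Raynaud \cite{IR}; see \cite{Yang,Zhang} for recent work on such unipotent groups. The problem is to decide how much of it comes from cycles.

\subsection{The Griffiths group}
Our main result is that all of it does. Let $M=H^1_{\mathrm{cris}}(A/W)$ be the Dieudonn\'e module of $A$, with operators $F$ and $V$. We set
\begin{equation}\label{eq:U}
U(A):=\Lambda^3_W M\,\big/\,\big\langle\, Fx\wedge y\wedge z-x\wedge Vy\wedge Vz\ :\ x,y,z\in M\,\big\rangle,
\end{equation}
where the brackets denote the additive subgroup generated by these elements.

\begin{thm}\label{thm:main}
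Let $p$ be any prime, and let $A$ be a supersingular abelian variety over $k=\overline{\F}_p$. There are isomorphisms
$$
\Griff^2(A)\xleftarrow{\ \sim\ }\CH^2(A)\{p\}\xrightarrow{\ \sim\ }U(A),
$$
compatible with pullback along homomorphisms and with Galois actions.
\end{thm}

\begin{cor}\label{cor:size}
Let $g=\dim A$.
\begin{enumerate}
\item For any model of $A$ over a finite field $\F_Q$, the group of $\Gal(k/\F_Q)$-invariants in $\Griff^2(A)$ has order $Q^{\binom g3}$. In particular, $\Griff^2(A)$ is infinite if $g\geq3$.
\item If $A=E^g$ for a supersingular elliptic curve $E$, then $\Griff^2(A)\cong H^3(A,\OO_A)\cong k^{\binom g3}$.
\end{enumerate}
\end{cor}

\begin{rem}\label{rem:Gregory}
These statements are incompatible with the main result of \cite{Gregory}, according to which torsion cycles of codimension $2$ on $A$ are algebraically trivial and $\Griff^2(A)=0$. For this reason we have made Section~\ref{sec:form} independent of the rest of the paper. Using only residues and the Cartier operator, it shows that the Ceresa cycle of the Fermat quartic in characteristic $3$ is already a counterexample to that vanishing statement (Example~\ref{ex:Ceresa}).
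\end{rem}

\subsection{The integral Tate conjecture at $p$}
For integral cycle maps of supersingular abelian varieties at primes $\ell\neq p$, we refer to Scavia and Suzuki \cite{SS}. At the prime $p$, the target of the cycle map is in general not finitely generated. Thus the Tate conjecture, which is known here, does not even imply that the cokernel is finite.

\begin{cor}\label{cor:Tate}
Let $A$ be a supersingular abelian variety over $k$. Every torsion element of $H^4(A,\Z_p(2))$ is the class of a unique element of $\CH^2(A)\{p\}$. The cycle map
$$
\CH^2(A)\otimes\Z_p\lra H^4(A,\Z_p(2))
$$
has finite cokernel, and it is surjective if $A=E^g$.
\end{cor}

\subsection{Cycles from Fermat curves}
Although $A$ is isogenous to $E^g$, Theorem~\ref{thm:main} does not reduce to that case. Indeed, $U(A)$ is killed by a power of $p$, so an isogeny of $p$-power degree may induce the zero map on it.

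We instead filter $M$ by the powers of the ideal $(F,V)$ and construct cycles one graded piece at a time. For this we use a sequence of Fermat curves whose crystalline cohomology contains supersingular summands that behave more and more like free Dieudonn\'e modules on one generator. Such a generator can be sent to any prescribed element of $M$ defined over the relevant finite field. Pulling back a single cycle from the cube of the Jacobian then gives every leading term, provided that one constant is nonzero. We test this constant on $E^3$, where its nonvanishing comes down to the residue of a logarithmic differential.

\subsubsection*{Outline}
In Section~\ref{sec:prelim}, we recall the map of Gros and Suwa and identify its target with $U(A)$. In Section~\ref{sec:form}, we construct an invariant of $1$-cycles from three $\alpha_p$-torsors and evaluate it on Fermat curves. Section~\ref{sec:Fermat} produces the required homomorphisms to Fermat Jacobians. We prove the results stated above in Section~\ref{sec:proof}.

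\subsubsection*{Conventions}
Throughout, $k=\overline{\F}_p$ and $W=W(k)$, with Frobenius $\sigma$. We write $H^i(X)$ for crystalline cohomology over $W$ and $\varphi$ for its Frobenius. For an abelian variety, $M(A)=H^1(A)$, with $F=\varphi$ and $V=pF^{-1}$. For a Dieudonn\'e module $M$ we put $\mm M=FM+VM$, and we set
$$
T(A):=M(A)/\mm M(A),
$$
a $k$-vector space. Homological equivalence is taken in $\ell$-adic cohomology, $\ell\neq p$. On a supersingular abelian variety it agrees with crystalline homological equivalence and with numerical equivalence, since the rational cohomology in even degrees is generated by divisors. The letter $E$ denotes a supersingular elliptic curve.

\section{Torsion cycles and crystalline cohomology}\label{sec:prelim}

This section contains the upper bound in Theorem~\ref{thm:main}, which follows from known results.

\subsection{Some semilinear algebra}
By an $F$-crystal we mean a finite free $W$-module $H$ with an injective $\sigma$-linear endomorphism $\varphi$.

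\begin{defn}
Let $N^rH=\{x\in H:\varphi x\in p^rH\}$ and $\varphi_r=p^{-r}\varphi$. We set
$$
U(H):=\coker(\varphi_2-1\colon N^2H\lra H).
$$
\end{defn}

\begin{lem}\label{lem:slopes}
Suppose that all slopes of $H$ are less than $2$. Then $\varphi_2-1$ is injective, and $U(H)$ is killed by a power of $p$. If in addition $p^2H\subset\varphi(H)$, then $U(H)=0$.
\end{lem}

\begin{proof}
The operator $\psi=\varphi_2^{-1}$ on $H[1/p]$ is topologically nilpotent. Hence $1-\psi$ is bijective on $H[1/p]$ and on each $\psi$-stable lattice. Since $\varphi_2-1=\varphi_2(1-\psi)$, this gives the injectivity. If $H'\subset N^2H$ is a $\psi$-stable lattice, then $(\varphi_2-1)H'=\varphi_2H'$ is a lattice, so it contains $p^nH$ for some $n$. Under the last hypothesis we may take $H'=N^2H=\psi H$, and then $\varphi_2H'=H$.
\end{proof}

If $A$ is supersingular, $H^i(A)=\Lambda^iM(A)$ has the single slope $i/2$, so the lemma applies for $i\leq3$. The relations in \eqref{eq:U} vanish modulo $\mm M$, so there is a natural surjection
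$$
\theta\colon U(A)\lra\Lambda^3_kT(A).
$$

\begin{lem}\label{lem:U}
Let $A$ be a supersingular abelian variety of dimension $g$.
\begin{enumerate}
\item We have $U(H^3(A))=U(A)$.
\item For a model of $A$ over $\F_Q$, the group $U(A)^{\Gal(k/\F_Q)}$ has order $Q^{\binom g3}$.
\item If $A=E^g$, then $\theta$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
Put $M=M(A)$ and $H=\Lambda^3M$.

(i) Choose a basis $x_1,\dots,x_{2g}$ of $M$ such that $px_1,\dots,px_g,x_{g+1},\dots,x_{2g}$ is a basis of $VM$. As $FVM=pM$, there is a second basis $(x_i')$ of $M$ with $Fx_i=x_i'$ for $i\leq g$ and $Fx_i=px_i'$ for $i>g$. For a set $I$ of three indices, $n(I)$ of which exceed $g$, the corresponding wedge products satisfy $\varphi x_I=p^{n(I)}x_I'$. So $N^2H$ has the basis $p^{\max(2-n(I),0)}x_I$. Every $W$-multiple of one of these vectors has the form $x\wedge Vy\wedge Vz$. Conversely, $\varphi_2(x\wedge Vy\wedge Vz)=Fx\wedge y\wedge z$. This proves (i), and it also shows that $H/\varphi_2N^2H$ has length $\binom g3$.

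(ii) Let $H_0$ be the third crystalline cohomology of the model, over $W(\F_Q)$. The bases above can be chosen over $W(\F_Q)$, so $N^2H=N^2H_0\otimes W$. If $\gamma$ is the Frobenius element of the Galois group, then $\gamma-1$ is surjective on $W$ and hence on $N^2H$. Taking invariants in $0\to N^2H\to H\to U(A)\to0$ gives
$$
U(A)^{\gamma}=H_0/(1-\psi)\varphi_2N^2H_0 .
$$
As $\psi$ is topologically nilpotent, the $\Q_p$-linear automorphism $1-\psi$ of $H_0[1/p]$ has unit determinant. The order of this group is therefore $[H_0:\varphi_2N^2H_0]=Q^{\binom g3}$.

(iii) The module $M(E)$ has a basis $v_0,v_1$ with $Fv_0=v_1$ and $Fv_1=pv_0$, and $T(E)$ is spanned by $v_0$. The K\"unneth summands of $H$ have the form $M(E)\otimes H^2(E)$ or $M(E)^{\otimes3}$. The latter is the sum of four $F$-crystals $Wv_I\oplus Wv_{I'}$, where $I$ and $I'$ are complementary binary words. All these summands map to zero in $\Lambda^3T(A)$ and satisfy the last hypothesis of Lemma~\ref{lem:slopes}, except for the copies of $Wv_{000}\oplus Wv_{111}$. On such a copy, $N^2$ has basis $p^2v_{000},v_{111}$, and
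$$
(\varphi_2-1)(p^2x\,v_{000}+y\,v_{111})=p(\sigma y-px)\,v_{000}+(\sigma x-y)\,v_{111}.
$$
Since $x\mapsto\sigma^2x-px$ is bijective on $W$, the image is $pWv_{000}\oplus Wv_{111}$. This is the kernel of the map to $T(E)^{\otimes3}$.
\end{proof}

\subsection{The $p$-adic Bloch map}
Let $X$ be smooth and projective over $k$. As usual, $H^i(X,\Z/p^n(2))=H^{i-2}_{\textup{\'et}}(X,W_n\Omega^2_{X,\log})$. Cohomology with coefficients in $\Z_p(2)$ and in $\Q_p/\Z_p(2)$ is obtained by passing to the derived limit and to the colimit. We use the following three facts.

\begin{enumerate}[label={\rm(\alph*)}]
\item The de Rham--Witt complex has a Nygaard filtration $\mathcal N^{\geq r}$, with divided Frobenius maps $\varphi_r\colon\mathcal N^{\geq r}\to W\Omega^\bullet_X$ which identify $\mathcal N^{\geq r}/\mathcal N^{\geq r+1}$ with $\tau_{\leq r}\Omega_X^\bullet$. The complex $R\Gamma(X,\Z_p(2))$ is the fiber of
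$$\varphi_2-1\colon R\Gamma(X,\mathcal N^{\geq2})\lra R\Gamma(X,W\Omega_X^\bullet),$$
and its reduction modulo $p^n$ is $R\Gamma(X,\Z/p^n(2))$. See \cite[Section 8.1]{BMS} and \cite[Section 1.4]{CTSS}.

\item (Mazur--Ogus, \cite[Theorem 8.26]{BO}.) Suppose that $H^*(X)$ is torsion-free and the Hodge--de Rham spectral sequence degenerates, as is the case for abelian varieties. Then $H^i(X,\tau_{\leq r}\Omega^\bullet_X)$ injects into $H^i(X)/p$, and its image is the reduction of $\varphi_rN^rH^i(X)$.

\item (Geisser--Levine, \cite[Section 8]{GL}.) Motivic cohomology satisfies
$$H^i_{\mathcal M}(X,\Z/p^n(2))\cong H^{i-2}_{\mathrm{Zar}}(X,W_n\Omega^2_{X,\log}),$$
naturally in $X$ and $n$.
\end{enumerate}

The injectivity in the next statement is due to Gros and Suwa \cite{GrosSuwa}. We recall an argument, as it makes the functoriality clear.

\begin{prop}\label{prop:Bloch}
Let $A$ be a supersingular abelian variety. There is an exact sequence
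\begin{equation}\label{eq:syn}
0\lra U(A)\lra H^4(A,\Z_p(2))\lra H^4(A)^{\varphi=p^2}\lra0,
\end{equation}
and the cycle map restricts to an injection
$$
\beta\colon\CH^2(A)\{p\}\lra U(A),
$$
compatible with pullbacks and Galois actions. The group $\CH^2(A)_{\mathrm{alg}}$ of algebraically trivial classes is a torsion group without $p$-torsion.
\end{prop}

\begin{proof}
We first claim that $H^i(A,\mathcal N^{\geq r})$ maps isomorphically onto $N^rH^i(A)$ for all $i$. This is clear for $r=0$. If it holds for $r$, then by (a) and (b) the maps $H^i(A,\mathcal N^{\geq r})\to H^i(A,\tau_{\leq r}\Omega^\bullet_A)$ are surjective, with kernels $N^{r+1}H^i(A)$. The long exact sequence gives the claim for $r+1$.

Now (a) and Lemma~\ref{lem:U}(i) give \eqref{eq:syn}. By Lemma~\ref{lem:slopes}, $U(H^2(A))=0$ and $\varphi_2-1$ is injective on $N^2H^3(A)$, so $H^3(A,\Z_p(2))=0$. The Bockstein map is therefore an isomorphism
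$$
H^3(A,\Q_p/\Z_p(2))\cong H^4(A,\Z_p(2))\{p\}=U(A).
$$
The first Zariski cohomology of an \'etale sheaf injects into its first \'etale cohomology. So by (c), the middle term of the exact sequence
$$
0\to H^3_{\mathcal M}(A,\Z(2))\otimes\Q_p/\Z_p\to H^3_{\mathcal M}(A,\Q_p/\Z_p(2))\to\CH^2(A)\{p\}\to0
$$
injects into $U(A)$. The left-hand term is divisible and $U(A)$ has finite exponent, so that term vanishes. This gives a natural injection $\beta$. It is the restriction of the cycle map, by the compatibility of the motivic and \'etale Bockstein maps.

Finally, $\CH^2(A)_{\mathrm{alg}}$ is generated by homomorphic images of groups of $k$-points of Jacobians, so it is torsion and divisible. Its $p$-primary part is a divisible subgroup of $U(A)$ and hence is zero.
\end{proof}

\section{A trilinear form on $\alpha_p$-torsors}\label{sec:form}

We now construct the invariant that will show our cycles to be nonzero. All sheaves in this section are Zariski sheaves, and curves are connected.

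\subsection{An invariant of $1$-cycles}
Let $C$ be a smooth projective curve over $k$, with Cartier operator $\Car\colon\Omega^1_C/d\OO_C\to\Omega^1_C$ and trace map $\Tr\colon H^1(C,\Omega_C^1)\to k$. For $\xi\in H^1(C,\Omega^1_C/d\OO_C)$, we put
$$
\int_C\xi:=(\Tr\Car\xi)^p\in k.
$$

\begin{prop}\label{prop:lambda}
Let $X$ be smooth and projective over $k$, and let $\xi\in H^1(X,\Omega^1_X/d\OO_X)$. There is a homomorphism $\lambda_\xi\colon\CH_1(X)\to k$ such that
$$
\lambda_\xi(f_*[C])=\int_Cf^*\xi
$$
for every morphism $f\colon C\to X$ from a smooth projective curve. It vanishes on algebraically trivial classes.
\end{prop}

\begin{proof}
Define $\lambda_\xi$ on cycles by applying the formula to the normalizations of integral curves in $X$. Pullback along a finite morphism of smooth curves commutes with $\Car$ and multiplies $\Tr$ by the degree. (In the inseparable case, the pullback of forms and the degree are both zero.) So the formula holds for all nonconstant $f$, and both sides vanish for constant $f$.

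By resolution of singularities for surfaces, rational equivalence is generated by the cycles $f_*\operatorname{div}(h)$, where $f\colon S\to X$ is a morphism from a smooth projective surface and $\operatorname{div}(h)=\sum n_iD_i$ has smooth components $D_i$. We must show that $\sum n_i\int_{D_i}f^*\xi=0$.

Let $\mathcal F=\sum_i\Omega^2_S(D_i)$, a subsheaf of the sheaf of rational $2$-forms. Residues give an exact sequence
$$
0\lra\Omega^2_S\lra\mathcal F\lra\bigoplus_i\Omega^1_{D_i}\lra0 .
$$
If $t$ is a local equation of $D_i$ and $\eta$ is a regular $1$-form, then $\Car(d\log t\wedge\eta)$ is a section of $\Omega^2_S(D_i)$ with residue $\Car(\eta|_{D_i})$. Indeed, in local coordinates $t,u$, the operator $\Car$ sends $\sum c_{a,b}t^au^b\,d\log t\wedge d\log u$ to $\sum c_{pa,pb}^{1/p}t^au^b\,d\log t\wedge d\log u$. Moreover, $d\log h\wedge db=-d(b\,d\log h)$ is killed by $\Car$. Thus
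$$
\eta\longmapsto\Car(d\log h\wedge\eta)
$$
defines a map of sheaves $\Omega^1_S/d\OO_S\to\mathcal F$, whose residue along $D_i$ is $n_i\Car(\eta|_{D_i})$.

It follows that the family $(n_i\Car(f^*\xi|_{D_i}))_i$ lifts to $H^1(S,\mathcal F)$, so its boundary in $H^2(S,\Omega^2_S)$ vanishes. The boundary maps $H^1(D_i,\Omega^1_{D_i})\to H^2(S,\Omega_S^2)$ are compatible with traces, which gives the required identity.

The last assertion holds because $\CH_1(X)_{\mathrm{alg}}$ is divisible and $k$ is killed by $p$.
\end{proof}

We obtain classes $\xi$ from the $k$-vector space
$$
H^1(X,\alpha_p)=H^0(X,\OO_X/\OO_X^p).
$$
The reader may take the right-hand side as the definition. The differential identifies it with the space of locally exact regular $1$-forms. The boundary map identifies it, semilinearly, with the kernel of Frobenius on $H^1(X,\OO_X)$.

\begin{const}\label{const:xi}
Let $s_1,s_2,s_3\in H^1(X,\alpha_p)$. If $b_2,b_3$ are local lifts of $s_2,s_3$ to $\OO_X$, the class of $b_2\,db_3$ modulo $d\OO_X$ is independent of the lifts. This gives a global section $s_2\,ds_3$ of the $\OO_X^p$-module $\Omega^1_X/d\OO_X$. Let $\delta s_1\in H^1(X,\OO_X^p)$ be the boundary of $s_1$, and set
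$$
\xi(s_1,s_2,s_3):=\delta s_1\cdot(s_2\,ds_3)\in H^1(X,\Omega^1_X/d\OO_X).
$$
This is compatible with pullback. On a curve $C$ we obtain a $k$-trilinear form
$$
\langle s_1,s_2,s_3\rangle:=\int_C\xi(s_1,s_2,s_3).
$$
\end{const}

Suppose that $s_1$ is represented at the generic point of $C$ by a rational function $w$. For each pole $P$ of $w$, choose $u_P\in k(C)$ such that $w-u_P^p$ is regular at $P$, and a regular form $\eta_P$ representing $s_2\,ds_3$ near $P$. Up to sign, $\delta s_1$ is the class of the family of principal parts $(u_P^p)$. Since $\Tr$ is the sum of the residues and $(\Res\Car\omega)^p=\Res\omega$, we get
\begin{equation}\label{eq:res}
\langle s_1,s_2,s_3\rangle=\pm\sum_P\Res_P(u_P^p\,\eta_P),
\end{equation}
with a sign depending only on conventions.

\begin{rem}
The expression $\Car(s_2\,ds_3)$ is Raynaud's pairing on locally exact differentials \cite{Raynaud}. The trilinear form is modeled on the map $\alpha_p^3\to\mathbb G_m$, $(x,y,z)\mapsto\exp(xyz)$, which comes from the Cartier self-duality of $\alpha_p$. Its role below is analogous to that of the iterated integrals in Harris's work on the complex Fermat quartic \cite{Harris}. We will not use either analogy.
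\end{rem}

\subsection{The case of Fermat curves}

\begin{prop}\label{prop:residue}
Let $q>1$ be a power of $p$, and let $j,m$ be positive integers prime to $p$ with $m>jq$. On the curve $C\colon X_1^m+X_2^m+X_3^m=0$, the functions
$$
w_i=\left(\frac{X_iX_{i+1}^{q-1}}{X_{i+2}^q}\right)^{j},\qquad i\in\Z/3,
$$
represent elements $s_i\in H^1(C,\alpha_p)$, and $\langle s_1,s_2,s_3\rangle=\pm jm\neq0$.
\end{prop}

\begin{proof}
The poles of $w_1$ are the $m$ points at which $X_3=0$. At such a point $P$, the function $t=X_3/X_2$ is a uniformizer, and $X_1/X_2=\zeta+O(t^m)$ with $\zeta^m=-1$. Hence
$$
w_1=(X_1/X_2)^j\,t^{-jq}=\zeta^jt^{-jq}+O(t^{m-jq}).
$$
The first term is a $p^{\mathrm{th}}$ power $u_P^p$, and the second is regular. So $w_1$ defines a section $s_1$ of $\OO_C/\OO_C^p$, and by symmetry the same holds for $w_2$ and $w_3$.

Both $w_2$ and $w_3$ are regular at $P$, and $w_3$ vanishes there to order $j$. As $w_1w_2w_3=1$, we find
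$$
\Res_P(u_P^p\,w_2\,dw_3)=\Res_P(w_1w_2\,dw_3)=\Res_P(dw_3/w_3)=j.
$$
We conclude by \eqref{eq:res}.
\end{proof}

\begin{ex}\label{ex:Ceresa}
Let $p$ be odd, $j=1$ and $m=q+1$. Then $C$ is the Hermitian curve, and its Jacobian $J$ is supersingular. An Abel--Jacobi embedding identifies $H^1(J,\OO_J)$ with $H^1(C,\OO_C)$, so the classes $s_i$ extend uniquely to $J$. Let $\xi=\xi(s_1,s_2,s_3)$ on $J$. Since $[-1]^*s_i=-s_i$, we have
$$
\lambda_\xi\big([C]-[-1]_*[C]\big)=2\langle s_1,s_2,s_3\rangle=\pm2\neq0 .
$$
Thus the Ceresa cycle of $C$ is not algebraically trivial. For $q=3$, it is a homologically trivial cycle of codimension $2$ on a supersingular abelian threefold. This is the example announced in Remark~\ref{rem:Gregory}.
\end{ex}

\section{Homomorphisms to Fermat Jacobians}\label{sec:Fermat}

We next choose $j,q,m$ so that the Jacobian of $C$ receives many homomorphisms from a given supersingular abelian variety.

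\begin{notation}\label{not:param}
Fix an integer $\nu\geq1$ and a positive multiple $r$ of $8\nu$. Let $j=2$ if $p$ is odd and $j=1$ if $p=2$. Put
$$
d=\frac{p^2+1}{j},\qquad q=p^r,\qquad m=d(q-1),\qquad Q=q^d=p^{dr}.
$$
Then $d\geq5$ is odd, $p^2\equiv-1$ and $q\equiv1$ modulo $d$, and $m$ divides $Q-1$. The hypotheses of Proposition~\ref{prop:residue} hold. We regard $C$ as a curve over $\F_Q$, and we set $J=\operatorname{Pic}^0_C$ and $H=H^1_{\mathrm{cris}}(C/W(\F_Q))$.

We identify the Dieudonn\'e module of $J$ with $H$ in the usual way. Thus a normalized Poincar\'e bundle on $(C\times J)_k$ has first Chern class $\pm\sum e^\vee\otimes e$, where $e$ runs through a basis of $H$ and $e^\vee$ through the dual basis for the cup product.
\end{notation}

\subsection{A supersingular summand}
We recall the structure of $H$; \textit{cf}.\ \cite{Weil,Katz}. Write the characters of $\mu_m^3/\mu_m$ as triples $\ba=(a,b,c)$ of elements of $\frac1m\Z/\Z$ with sum zero. Let $|\ba|=\{a\}+\{b\}+\{c\}$ be the sum of the fractional parts. Then $H=\bigoplus H_\ba$, where $\ba$ runs through the triples with no zero entry, and each $H_\ba$ has rank one. The cup product pairs $H_\ba$ perfectly with $H_{-\ba}$.

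The line $H_\ba/p$ is spanned by a regular differential exactly when $|\ba|=1$. The regular differentials form the kernel of $F$ on $H/p$, and $pH\subset FH$, so
\begin{equation}\label{eq:F}
FH_{\ba}=pH_{p\ba}\ \text{ if }|\ba|=1,\qquad FH_\ba=H_{p\ba}\ \text{ if }|\ba|=2.
\end{equation}
Finally, there is a character $\chi$ of $\F_Q^\times$ of order $m$ such that the linear map $F^{dr}$ acts on $H_\ba$ by
\begin{equation}\label{eq:Jacobi}
-Q^{-1}\,G(\chi^{ma})\,G(\chi^{mb})\,G(\chi^{mc}).
\end{equation}
Here $G(\eta)=\sum_{x\neq0}\eta(x)\Psi(\operatorname{tr}x)$ is the Gauss sum attached to a nontrivial character $\Psi$ of $\F_p$.

The nonzero regular differential $dw_i$ is an eigenvector; let $\ba_i$ be its character. Then
$$
\ba_1=(a,b,-qa),\qquad a=j/m,\qquad b=(q-1)a=j/d,
$$
and $\ba_2,\ba_3$ are the cyclic permutations of $\ba_1$. We fix a generator $e^{(i)}$ of $H_{-\ba_i}$.

\begin{lem}\label{lem:walk}
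Let $\ba=\ba_i$ and $e=e^{(i)}$ for some $i$. For $l\geq0$, let $n_l$ be the integer such that $e_l:=p^{-n_l}F^le$ generates $H_{-p^l\ba}$.
\begin{enumerate}
\item We have $F^{dr}e=p^{dr/2}e$.
\item We have $e_l=F^le$ for $0\leq l\leq r$, and $e_l=V^{dr-l}e$ for $(d-1)r\leq l\leq dr$.
\item We have $l-2n_l\geq r-2$ for $r\leq l\leq(d-1)r$.
\item The characters $p^l\ba$, for $0\leq l<dr$, are distinct.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry we may assume that $i=1$.

(i) The three characters in \eqref{eq:Jacobi} for $-\ba$ are $\chi^{-j}$, $\eta:=\chi^{-j(q-1)}$ and $\chi^{jq}$. A Gauss sum is unchanged when its character is raised to the power $p$. So, by the choice of $j$,
$$
G(\chi^{-j})G(\chi^{jq})=G(\chi^{-j})G(\chi^j)=\chi^j(-1)\,Q=Q.
$$
The character $\eta$ has order $d$, so it is the composite of the norm with a character $\eta_0$ of $\F_{p^4}^\times$ of order $d$. Since $\eta_0^{p^2}=\eta_0^{-1}$ and $d$ is odd, $G(\eta_0)^2=\eta_0(-1)p^4=p^4$. As $8$ divides $r$, the Hasse--Davenport relation gives
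$$-G(\eta)=(-G(\eta_0))^{dr/4}=p^{dr/2}.$$

(ii) and (iii). Put $\epsilon_l=1$ if $\{p^la\}+\{p^lb\}<1$, that is, if $|{-p^l\ba}|=2$. Put $\epsilon_l=-1$ otherwise. By \eqref{eq:F},
$$
h_l:=l-2n_l=\epsilon_0+\dots+\epsilon_{l-1}.
$$
Write $l=tr+u$ with $0\leq t<d$ and $0\leq u<r$. Then $b_u:=\{p^ub\}=\{p^lb\}$ has exact denominator $d$. Moreover,
$$q^ta=a+(1+q+\dots+q^{t-1})b\equiv a+tb \pmod{\Z},$$
and $0<p^ua<1/d$ because $jp^u\leq jq/p<q-1$. Hence $\{p^la\}=\{tb_u\}+p^ua$, and
$$
\epsilon_l=1\iff\{tb_u\}+b_u<1.
$$
For $t=0$ this always holds. For $t=d-1$ the sum on the right equals $1$, so it never holds. For $1\leq t\leq d-2$, neither $tb_u$ nor $(t+1)b_u$ is an integer. Since $b_{u+2}=1-b_u$, replacing $u$ by $u+2$ then replaces the sum $S\neq1$ by $2-S$, and so changes the sign of $\epsilon_l$. In this range the $\epsilon_l$ therefore fall into consecutive blocks of four with sum zero.

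It follows that $h_l=l$ for $l\leq r$, that $h_l\geq r-2$ for $r\leq l\leq(d-1)r$, and that $h_l=dr-l$ for $(d-1)r\leq l\leq dr$. In the last range $n_l=l-dr/2$, so (i) gives $e_l=p^{dr-l}F^{l-dr}e=V^{dr-l}e$.

(iv) The period $l_0$ of the sequence $p^l\ba$ divides $dr$, and $(dr/l_0)h_{l_0}=h_{dr}=0$. Since $h_l>0$ for $0<l<dr$, we get $l_0=dr$.
\end{proof}

\subsection{Prescribing the image of the generator}

\begin{prop}\label{prop:hom}
Let $A$ be an abelian variety over $\F_{p^{2\nu}}$ whose Frobenius endomorphism is $[p^\nu]$. Let $M_Q$ be the Dieudonn\'e module of $A_{\F_Q}$ over $W(\F_Q)$. For every $i\in\{1,2,3\}$ and $x\in M_Q$, there is a homomorphism $\rho\colon A_{\F_Q}\to J$ over $\F_Q$ such that
$$
\rho^*e^{(i)}\equiv x\pmod{\mm M_Q},\qquad \rho^*H_\ba\subset\mm M_Q\quad\text{for all }\ba\neq-\ba_i .
$$
\end{prop}

\begin{proof}
Using Lemma~\ref{lem:walk}(iv), define a $W(\F_Q)$-linear map $\pi\colon H\to M_Q[1/p]$ by
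$$\pi(e_l)=p^{-n_l}F^lx\qquad(0\leq l<dr)$$
and by zero on the remaining eigenlines. We have $F^{dr}x=p^{dr/2}x$ by the hypothesis on $A$. Together with Lemma~\ref{lem:walk}(i), this shows that $\pi$ commutes with $F$.

We claim that $\pi(e_l)\in\mm M_Q$ for $0<l<dr$. In the two ranges of Lemma~\ref{lem:walk}(ii), this element is $F^lx$ or $V^{dr-l}x$. In the middle range, the equality $F^{2\nu}M_Q=p^\nu M_Q$ shows that it lies in $p^cM_Q$, where
$$
c=\nu\left\lfloor\frac l{2\nu}\right\rfloor-n_l>\frac{l-2n_l}2-\nu\geq\frac r2-1-\nu>0 .
$$
This proves the claim. In particular, $\pi$ is a homomorphism of Dieudonn\'e modules $H\to M_Q$.

By Tate's theorem at $p$ \cite{WM}, the map $\Hom(A_{\F_Q},J)\otimes\Z_p\to\Hom_{F,V}(H,M_Q)$ is bijective. Hence some $\rho$ satisfies $\rho^*\equiv\pi$ modulo $p$.
\end{proof}

\begin{rem}
The positive sign in Lemma~\ref{lem:walk}(i) is what allows $x$ to be rational over $\F_Q$. Our abelian varieties may only be defined over large finite fields, where their Frobenius is a positive integer. This is why we do not use the Hermitian curves, whose Frobenius over $\F_{q^2}$ is $-q$.
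\end{rem}

\section{Construction of the cycles}\label{sec:proof}

\subsection{Leading terms}
For supersingular abelian varieties $A_1,A_2,A_3$ over $k$, let
$$
\tau\colon\CH^2(A_1\times A_2\times A_3)\{p\}\lra T(A_1)\otimes_kT(A_2)\otimes_kT(A_3)
$$
be the composite of $\theta\circ\beta$ with the projection onto this summand of $\Lambda^3T(A_1\times A_2\times A_3)$. It is compatible with pullback in each factor and with Galois actions. By Proposition~\ref{prop:Bloch} and Lemma~\ref{lem:U}(iii), it is injective when $A_1=A_2=A_3=E$.

\begin{prop}\label{prop:top}
The map $\tau$ is surjective.
\end{prop}

Choose $\nu$ such that $A_1,A_2,A_3$ and $E$ have models over $\F_{p^{2\nu}}$ with Frobenius $[p^\nu]$. This is possible because the Frobenius of a supersingular abelian variety is semisimple and its normalized eigenvalues are roots of unity. We fix these models and use Notation~\ref{not:param}, with $r$ an arbitrary positive multiple of $8\nu$. The following cycle is a version of the modified diagonal of Gross and Schoen \cite{GrossSchoen}.

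\begin{const}\label{const:Z}
Let $B\subset J$ be the reduced identity component of the kernel of $\mathrm{Frob}_Q-[p^{dr/2}]$. It is a supersingular abelian variety over $\F_Q$, and every homomorphism in Proposition~\ref{prop:hom} factors through it. Choose $c\in C(k)$, and let $\LL$ be the restriction to $(C\times B)_k$ of the Poincar\'e bundle trivial along $\{c\}\times J$. Let $\LL_1,\LL_2,\LL_3$ be its three pullbacks to $(C\times B^3)_k$, and set
$$
Z:=\mathrm{pr}_{B^3*}\big(c_1(\LL_1)\,c_1(\LL_2)\,c_1(\LL_3)\big)\in\CH^2(B^3_k).
$$
\end{const}

\begin{lem}\label{lem:Z}
The class $Z$ is torsion, and its $p$-primary component $Z_p$ is fixed by $\Gal(k/\F_Q)$.
\end{lem}

\begin{proof}
Since $(1\times[n])^*\LL\cong\LL^{\otimes n}$, we have $[n]^*Z=n^3Z$. Let $n$ be a power of $p^{dr/2}$ such that $c$ is rational over $\F_{n^2}\supset\F_Q$. Then $Z$ is defined over that field, and $[n]$ is the corresponding Frobenius endomorphism of $B^3$. Pullback by it multiplies codimension $2$ cycles defined over $\F_{n^2}$ by $n^4$. Thus $(n^4-n^3)Z=0$.

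Changing $c$ twists $\LL$ by the pullback of an algebraically trivial line bundle on $B_k$, so it changes $Z$ by an algebraically trivial class. By the last assertion of Proposition~\ref{prop:Bloch}, $Z_p$ is independent of $c$. It is therefore Galois invariant.
\end{proof}

By the lemma, the tensor $\tau(Z_p)\in T(B_k)^{\otimes3}$ is rational over $\F_Q$. Since $B\to J$ is a closed immersion, $H$ surjects onto the Dieudonn\'e module of $B$, so we may lift $\tau(Z_p)$ to $(H/p)^{\otimes3}$. Fix a lift, decompose it into tensor products of eigenlines, and let
$$
\kappa\in\F_Q
$$
be the coefficient of $e^{(1)}\otimes e^{(2)}\otimes e^{(3)}$.

Let $\bar x_i\in T(A_i)$ be rational over $\F_Q$. Let $\rho_i\colon A_i\to B_k$ be given by Proposition~\ref{prop:hom} for the index $i$ and a lift of $\bar x_i$. The map $H\to T(A_i)$ induced by $\rho_i$ sends $e^{(i)}$ to $\bar x_i$ and kills all other eigenlines. Therefore
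\begin{equation}\label{eq:kappa}
\tau\big((\rho_1\times\rho_2\times\rho_3)^*Z_p\big)=\kappa\cdot\bar x_1\otimes\bar x_2\otimes\bar x_3 .
\end{equation}
This formula also holds, with the same $\kappa$, when each $A_i$ is replaced by $E$.

\begin{lem}\label{lem:kappa}
The constant $\kappa$ is nonzero.
\end{lem}

\begin{proof}
Take homomorphisms $\rho_i\colon E\to B_k$ as above, with each $\bar x_i$ a nonzero element of $T(E)=H^1(E,\OO_E)$. Put $Z_E=(\rho_1\times\rho_2\times\rho_3)^*Z$, a torsion class in $\CH_1(E^3)$. Since $\tau$ is injective on $\CH^2(E^3)\{p\}$, it suffices by \eqref{eq:kappa} to show that $Z_E$ has nonzero $p$-primary component. We do so by finding $\xi$ with $\lambda_\xi(Z_E)\neq0$.

The bundle $(1\times\rho_i)^*\LL$ on $C_k\times E$ is trivial along $\{c\}\times E$ and $C_k\times\{0\}$. So there is a morphism $f_i\colon C_k\to E$ with
\begin{equation}\label{eq:Poincare}
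(1\times\rho_i)^*\LL\cong(f_i\times1)^*\OO\big(\Delta-E\times\{0\}-\{0\}\times E\big).
\end{equation}
Take first Chern classes in $H^1_{\mathrm{dR}}(C_k)\otimes H^1_{\mathrm{dR}}(E)$, and project the second factor to $T(E)$. On the left we get $\pm e^{(i)\vee}\otimes\bar x_i$, where $e^{(i)\vee}$ generates $H_{\ba_i}$. On the right we get $f_i^*\omega\otimes u$, where $\omega$ generates $H^0(E,\Omega^1_E)$ and $u$ generates $T(E)$. Thus $f_i^*\omega$ is a nonzero eigenform with character $\ba_i$, so $f_i^*\omega=t_i\,dw_i$ with $t_i\in k^\times$.

As $E$ is supersingular, $\omega=ds$ for some $s\in H^1(E,\alpha_p)$. Then $f_i^*s=t_is_i$, with $s_i$ as in Proposition~\ref{prop:residue}. Let
$$\xi=\xi(\mathrm{pr}_1^*s,\mathrm{pr}_2^*s,\mathrm{pr}_3^*s)$$
on $E^3$. The homomorphism $\lambda_\xi$ vanishes on any curve on which some projection $\mathrm{pr}_i$ is constant, because $\mathrm{pr}_i^*s$ restricts to zero there.

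Write $(P,y_1,y_2,y_3)$ for a point of $C_k\times E^3$. By base change and \eqref{eq:Poincare}, $Z_E$ is the pushforward to $E^3$ of
$$
\prod_{i=1}^3\Big([y_i=f_i(P)]-[y_i=0]-\big[f_i^*(0)\times E^3\big]\Big).
$$
The product of the three first terms pushes forward to $f_*[C_k]$, where $f=(f_1,f_2,f_3)$. A product involving some $[y_i=0]$ is supported where $y_i$ is constant. A product involving two terms of the third kind is zero. A product of one term of the third kind with two of the first is a sum of curves on which two coordinates are constant. Hence, by Propositions~\ref{prop:lambda} and~\ref{prop:residue},
$$
\lambda_\xi(Z_E)=\lambda_\xi(f_*[C_k])=t_1t_2t_3\langle s_1,s_2,s_3\rangle\neq0 .
$$
Since $\lambda_\xi$ kills torsion of order prime to $p$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:top}]
Let $\bar x_i\in T(A_i)$ be arbitrary. Choose $r$ so divisible that all three are rational over $\F_Q$. By Lemma~\ref{lem:kappa} we have $\kappa\in\F_Q^\times$, so we may apply \eqref{eq:kappa} to $\kappa^{-1}\bar x_1,\bar x_2,\bar x_3$. The image of $\tau$ thus contains every pure tensor, and these generate the target additively.
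\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show that the injection $\beta$ is surjective. Let $L\subset U(A)$ be its image, and put $M=M(A)$. For $n\geq0$, let $U^n\subset U(A)$ be the subgroup generated by the classes of the elements
$$
x_1\wedge x_2\wedge x_3,\qquad x_i\in\mm^{n_i}M,\qquad n_1+n_2+n_3=n .
$$
Then $U^0=U(A)$. Both $F$ and $V$ are topologically nilpotent on $M$, and $U(A)$ is killed by a power of $p$, so $U^n=0$ for large $n$. It therefore suffices to show that $U^n\subset L+U^{n+1}$.

Let $x_i$ and $n_i$ be as above. The Dieudonn\'e submodule $M_i=\mm^{n_i}M$ has finite colength, so there is an isogeny $\pi_i\colon A\to A_i$ such that $\pi_i^*$ identifies $M(A_i)$ with $M_i$. Put $X=A_1\times A_2\times A_3$. By Proposition~\ref{prop:top}, there is a class $Y\in\CH^2(X)\{p\}$ with $\tau(Y)=\bar x_1\otimes\bar x_2\otimes\bar x_3$.

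Let $o_i$ be the endomorphism of $X$ which sets the $i^{\mathrm{th}}$ coordinate equal to zero. On $H^3(X)$, the operator $\prod_i(1-o_i^*)$ is the projector onto the K\"unneth summand $M_1\otimes M_2\otimes M_3$. Applying it to $Y$ does not change $\tau(Y)$. So we may assume that $\beta(Y)$ is represented by an element of this summand. That element is congruent to $x_1\otimes x_2\otimes x_3$ modulo
$$
\mm M_1\otimes M_2\otimes M_3+M_1\otimes\mm M_2\otimes M_3+M_1\otimes M_2\otimes\mm M_3 .
$$
Pullback along $\pi=(\pi_1,\pi_2,\pi_3)\colon A\to X$ induces the wedge product $M_1\otimes M_2\otimes M_3\to\Lambda^3M$. Hence
$$\beta(\pi^*Y)\equiv x_1\wedge x_2\wedge x_3\pmod{U^{n+1}},$$
as required.

It remains to compare $\CH^2(A)\{p\}$ with the Griffiths group. Torsion classes are homologically trivial, so there is a map $\CH^2(A)\{p\}\to\Griff^2(A)$. It is injective since $\CH^2(A)_{\mathrm{alg}}$ has no $p$-torsion. By Proposition~\ref{prop:Bloch} and Theorem~\ref{thm:GJ}, the group of homologically trivial classes is torsion and its quotient $\Griff^2(A)$ is $p$-primary. The map is therefore surjective as well.
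\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:size}]
Combine Theorem~\ref{thm:main} with parts (ii) and (iii) of Lemma~\ref{lem:U}, noting that $T(E^g)=H^1(E^g,\OO)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Tate}]
The first assertion follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:Bloch}. By \eqref{eq:syn}, the cokernel of the cycle map is then that of
$$
\CH^2(A)\otimes\Z_p\lra H^4(A)^{\varphi=p^2}.
$$
The target is a finitely generated $\Z_p$-module and $A$ is isogenous to $E^g$, so it suffices to prove surjectivity for $A=E^g$.

Call the elements of $H^{2i}(E^g)^{\varphi=p^i}$ Tate classes. Since $\End(E)\otimes\Z_p$ gives all endomorphisms of the Dieudonn\'e module $M(E)$, the Tate classes in degree $2$ are $\Z_p$-combinations of divisor classes. This settles the K\"unneth summands of $H^4(E^g)$ having a factor $H^2(E)$.

The other summands are copies of $M(E)^{\otimes4}$, which we decompose into $F$-crystals $Wv_I\oplus Wv_{I'}$ as in Lemma~\ref{lem:U}. On $S=Wv_{01}\oplus Wv_{10}$ the map $\varphi/p$ is bijective, so $S$ has a basis of Tate classes. Hence every Tate class in $S\otimes M(E)^{\otimes2}$ is a sum of products of Tate classes of degree $2$. After permuting the factors, this covers all the pieces except $Wv_{0000}\oplus Wv_{1111}$.

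The Tate classes in that piece are $p^2b\,v_{0000}+\sigma(b)\,v_{1111}$ with $b\in W(\F_{p^2})$. Such a class differs from the product of Tate classes
$$
\big(pb\,v_{00}+\sigma(b)\,v_{11}\big)\otimes\big(p\,v_{00}+v_{11}\big)
$$
by a Tate class in $Wv_{0011}\oplus Wv_{1100}$, which has already been treated.
\end{proof}

\end{document}
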